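# Singular limits of smooth harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of smooth harmonic maps from the three-ball to the round two-sphere is not closed in the strong $W^{1,2}$ topology. The limit we construct has quadratic polynomial boundary values and exactly one singular point, at which its only tangent map is constant. We also show that weak limits of smooth harmonic maps from the three-ball can have interior singularities for every closed target which is not aspherical, whatever its metric. If the target has non-trivial $\pi_3$, such singularities cannot be avoided in one-parameter families of boundary values.

## 1. Introduction

This paper is about the closure of the set of smooth harmonic maps
$$u\colon \overline B\to N,$$
where $B\subset\mathbb R^3$ is the open unit ball and $N$ is a closed, connected Riemannian manifold. The main example is the round sphere $N=S^2$, for which the equation is
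$$\Delta u+|\nabla u|^2u=0 .$$

A sequence of solutions with bounded energy $\int|\nabla u|^2$ has a subsequence converging weakly in $W^{1,2}$. Smooth convergence can fail in two ways: energy may concentrate along curves, or the limit may be singular. To see the first phenomenon, dilate a conformal map $\mathbb C\to S^2$ and add a third variable. The limit in that example is constant. We are concerned with the second phenomenon.

**Question 1.1.** For which targets can a limit of smooth harmonic maps be singular? Can this happen for $N=S^2$ when no energy is lost?

The question is related to several lines of earlier work.

- Schoen [Sch84] showed that the convergence is smooth outside a closed set of locally finite length. Lin [Lin99] proved that this set is rectifiable, and that it is empty if $N$ carries no harmonic two-sphere. The lost energy is quantized, by Lin–Rivière [LR02] for spheres and Naber–Valtorta [NV24] in general.
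- For round spheres of dimension at least three, the singular equator map is a limit of smooth rotationally symmetric solutions [JK83]. This construction needs a direction normal to the equator $S^2$.
- Singularities of energy minimizing maps to $S^2$ have degree $\pm1$ [BCL86], so they do not occur in strong limits of smooth maps. Hardt, Lin and Poon [HLP92] found stationary maps with singularities of degree zero by minimizing a relaxed energy among axially symmetric maps. Ding and Wang [DW11] gave degree zero boundary values with no smooth harmonic extension in that symmetry class. Without symmetry, a smooth harmonic extension always exists, by recent work of Tao, Zhou and Zou [TZZ26].
- Stationary maps can have non-stationary weak limits [DLL03] and, for specially constructed targets, very large singular sets [JLY26].

There is a good reason to expect that strong limits of smooth harmonic maps to $S^2$ are smooth. Suppose that the rescalings of such a limit at some point converge strongly. The tangent map then has degree zero. A harmonic map $S^2\to S^2$ of degree zero is constant, so the point is regular.

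*We show that this expectation is false.* Write points of $\mathbb R^3=\mathbb C\times\mathbb R$ as $(z,s)$, and for $b\in\mathbb R$ define $g_b\colon\partial B\to S^2$ by
$$g_b(z,s)=\frac{\big(2z(s+ib),\ s^2+b^2-|z|^2\big)}{1+b^2}. \tag{1.1}$$

**Theorem 1.2.** *There are real numbers $b_i\to b$, smooth harmonic maps $u_i\colon\overline B\to S^2$ with boundary values $g_{b_i}$, and a stationary harmonic map $u\colon B\to S^2$ with the following properties.*

1. *$u_i\to u$ strongly in $W^{1,2}(B)$ and smoothly on compact subsets of $\overline B\setminus\{0\}$.*
2. *$u$ is discontinuous at $0$.*
3. *As $r\to0$, the maps $u(r\,\cdot)$ converge weakly to a constant, and their energy measures converge to $8\pi$ times the length measure on the axis $\{z=0\}$.*

**Remark 1.3.** The behaviour in (3) is that of the Hardt–Lin–Poon singularities. To our knowledge, it was not known that a singularity of this kind, or of any kind, occurs in a strong limit of smooth harmonic maps $B\to S^2$. Our proof does not identify $b$.

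**Remark 1.4.** Adding variables gives strong limits with singular sets of codimension three in every dimension $n\geq3$. The target can be replaced by any manifold containing a totally geodesic round two-sphere, such as $\mathbb{CP}^k$.

Our second result requires no symmetry. Suppose that $N$ is not aspherical. Then $\pi_k(N)\neq0$ for some $k\geq3$, because a non-contractible $K(A,2)$ has homology in infinitely many degrees. Take the least such $k$ and set $m=k-2$. Call a smooth family of maps $g_p\colon\partial B\to N$, $p\in S^m$, *essential* if

- it contains a constant map,
- it lifts to the universal cover of $N$, and
- it is not homotopic to a family of constant maps.

Every non-zero element of $\pi_k(N)$ gives an essential family, by composition with $S^m\times\partial B\to S^m\wedge\partial B=S^k$.

**Theorem 1.5.** *Let $N$ be a closed, connected Riemannian manifold which is not aspherical, and let $(g_p)$ be an essential family. There are $p_i\to p$ and smooth harmonic maps $u_i\colon\overline B\to N$ with boundary values $g_{p_i}$ which converge, weakly in $W^{1,2}(B)$ and smoothly near $\partial B$, to a map that is discontinuous at some point of $B$.*

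**Remark 1.6.** Together with Lin's theorem, this answers the first part of Question 1.1 for all targets except aspherical manifolds carrying a harmonic two-sphere. For surfaces the answer is complete and independent of the metric: singular limits exist exactly for $S^2$ and $\mathbb{RP}^2$. If $\pi_3(N)\neq0$, then $m=1$, so every essential *loop* of boundary values meets a singular limit.

Both theorems rest on the same observation. Constant boundary values have a unique smooth harmonic extension [KW84]. If the space of solutions over a family of boundary values were compact, it would therefore have degree one over the family, and topology can forbid this. The analytic work consists in showing that compactness fails in the way claimed, and not by bubbling along a curve with a smooth limit.

Section 2 contains the energy estimates and Section 3 the degree argument. In Section 4 we prove Theorem 1.2, using a maximum principle which controls the size of bubbles. In Section 5 we exclude concentration at the boundary and prove Theorem 1.5. The standard results we use are listed as (F1)–(F5) in Appendix A.

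## 2. Energy estimates

In this section we record versions of the monotonicity formula and of Schoen's small energy estimate [Sch84] which hold up to the boundary. Let $u\colon\overline B\to N$ be a smooth harmonic map with boundary values $g$.

### 2.1 The stress tensor

The tensor
$$S_u=|\nabla u|^2\,\mathrm{Id}-2(\partial_ju\cdot\partial_ku)_{j,k}$$
is divergence-free. Its trace is $|\nabla u|^2$, and its operator norm is at most $|\nabla u|^2$.

**Lemma 2.1.** *Let $X$ be a smooth vector field such that $X\cdot\nu>0$ at every point of $\partial B$ where $X\neq0$. Then*
$$\int_B\langle S_u,\nabla X\rangle\leq\int_{\partial B}\frac{|X|^2}{X\cdot\nu}\,|\nabla g|^2, \tag{2.1}$$
*where the quotient is taken to be zero when $X=0$. Moreover,*
$$\int_B|\nabla u|^2+\int_{\partial B}|\partial_\nu u|^2=\int_{\partial B}|\nabla g|^2. \tag{2.2}$$

*Proof.* By the divergence theorem, the left-hand side of (2.1) equals
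$$\int_{\partial B}(X\cdot\nu)\big(|\nabla g|^2-|\partial_\nu u|^2\big)-2\,\partial_\nu u\cdot dg(X^\top),$$
where $X^\top$ is the tangential part of $X$. Completing the square in $\partial_\nu u$ gives (2.1), and taking $X=x$ gives (2.2). ∎

In particular, $u$ is constant whenever $g$ is.

### 2.2 Monotonicity and small energy

Set $E(a,r)=\int_{B\cap B_r(a)}|\nabla u|^2$.

**Lemma 2.2.** *Suppose that $|\nabla g|\leq K$ and $a\in\overline B$. Then $r^{-1}E(a,r)+8\pi K^2r$ is non-decreasing in $r$, and $E(a,r)\leq18\pi K^2r$.*

*Proof.* Take $X=\eta(|x-a|)(x-a)$ with $\eta\geq0$ non-increasing. On $\partial B$ we have $(x-a)\cdot\nu\geq\frac12|x-a|^2$, so $|X|^2/(X\cdot\nu)\leq2\eta$. In $B$,
$$\langle S_u,\nabla X\rangle\geq\big(\eta+|x-a|\eta'\big)|\nabla u|^2 .$$
Let $\eta$ tend to the indicator function of $[0,r]$. By convexity, $\partial B\cap B_r(a)$ has area at most $4\pi r^2$. Hence $E-r\,\partial_rE\leq8\pi K^2r^2$ for almost every $r$, which is the first claim. The second follows by comparison with $r=2$, since $E(a,2)\leq4\pi K^2$ by (2.2). ∎

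**Lemma 2.3.** *For every $K$ there are $\varepsilon_0,r_0\in(0,1)$ with the following property. If $\|g\|_{C^2}\leq K$, $a\in\mathbb R^3$, $r\leq r_0$ and $E(a,r)\leq\varepsilon_0r$, then $|\nabla u|\leq8/r$ on $\overline B\cap B_{r/4}(a)$.*

*Proof.* Let $x_0$ maximize $(r/2-|x-a|)\,|\nabla u(x)|$ on $\overline B\cap\overline B_{r/2}(a)$. It suffices to show that the maximum is less than $2$. Suppose not, and set $\ell=|\nabla u(x_0)|$. Then $1/\ell\leq r/4$, and $|\nabla u|\leq2\ell$ on $\overline B\cap B_{1/\ell}(x_0)$.

Applying (F1) to $u(x_0+x/\ell)$ gives $\ell\,E(x_0,1/\ell)\geq c$, with $c>0$ depending only on $K$ and $N$. On the other hand, Lemma 2.2 gives
$$\ell\,E(x_0,1/\ell)\leq\frac2rE(x_0,r/2)+4\pi K^2r\leq2\varepsilon_0+4\pi K^2r_0 .$$
This is a contradiction for small $\varepsilon_0$ and $r_0$. ∎

### 2.3 The blow-up set

Let $u_i\colon\overline B\to N$ be smooth harmonic maps whose boundary values converge smoothly to $g$. By (2.2), after passing to a subsequence,
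$$u_i\rightharpoonup u\ \text{ in }W^{1,2}(B),\qquad|\nabla u_i|^2dx\rightharpoonup\mu\ \text{ as measures on }\overline B .$$
In this situation we say that $(u_i)$ *has limit* $(u,\mu)$. By Lemma 2.2, $\mu(B_r(a))\leq Cr$, and the density
$$\Theta(a)=\lim_{r\to0}r^{-1}\mu(B_r(a))$$
exists at every $a\in\overline B$. The *blow-up set* is $\mathcal S=\{\Theta>0\}$.

By Lemma 2.3 and (F1), if $\mu(\overline B_r(a))<\varepsilon_0r$ for some $r\leq r_0$, then $u_i\to u$ smoothly near $a$. This gives the following dichotomy.

**Corollary 2.4.** *The convergence is smooth on compact subsets of $\overline B\setminus\mathcal S$. If $a\in\mathcal S$, then $\mu(\overline B_r(a))\geq\varepsilon_0r$ for all $r\leq r_0$.*

Thus $\mathcal S$ is closed and has finite length. Such a set has zero capacity, so $u$ is weakly harmonic.

## 3. Families of boundary values

In this section we show that a compact family of solutions containing a constant map has degree one over the parameter space.

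Let $N\subset\mathbb R^L$. Let $\Gamma\subset\mathrm O(3)\times\mathrm O(L)$ be a compact subgroup, possibly trivial, whose action on $\mathbb R^L$ preserves $N$. Let $(g_p)$ be a smooth family of $\Gamma$-equivariant maps $\partial B\to N$, parametrized by $P=S^m$ with $m\geq1$, such that $g_{p_0}$ is a constant $q$. Consider
$$\mathcal M=\{(p,u)\mid u\colon\overline B\to N\text{ is smooth, equivariant and harmonic, } u|_{\partial B}=g_p\}$$
with the $C^3$ topology.

**Proposition 3.1.** *Suppose that $\mathcal M'\subset\mathcal M$ is open and compact and contains $(p_0,q)$. Then there are a closed oriented $m$-manifold $Z$, a map $f\colon Z\to P$ of degree one, and a continuous family of continuous equivariant maps $u_\zeta\colon\overline B\to N$, $\zeta\in Z$, with boundary values $g_{f(\zeta)}$.*

*Proof.* Let $\Pi$ be the nearest point projection from a tubular neighborhood of $N$, and let $h_p\colon\overline B\to\mathbb R^L$ be the linear harmonic extension of $g_p$. Let $\mathcal X$ be the Banach space of equivariant maps in $C^3(\overline B,\mathbb R^L)$ which vanish on $\partial B$. On the open set of $(p,\xi)\in P\times\mathcal X$ for which $u=h_p+\xi$ takes values in the tubular neighborhood, define
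$$\mathcal K(p,\xi)=\Delta^{-1}\Big(\sum_jD^2\Pi(u)(\partial_ju,\partial_ju)\Big)\in\mathcal X .$$
By the Schauder estimates, $\mathcal K$ is continuous and locally compact, and solutions of $\xi=\mathcal K(p,\xi)$ are smooth.

These solutions take values in $N$, by an argument of Eells and Sampson [ES64]. Indeed, for $n=u-\Pi(u)$ the equation gives $\Delta n=-D\Pi(u)\Delta u$, which is orthogonal to $n$. So $|n|^2$ is subharmonic, and it vanishes on $\partial B$. Hence the solutions are exactly the elements of $\mathcal M$.

Choose a bounded open neighborhood $\mathcal U$ of $\mathcal M'$ such that $\mathcal K$ is defined and compact on $\overline{\mathcal U}$, and $\overline{\mathcal U}\cap\mathcal M=\mathcal M'$. Then $\|\xi-\mathcal K(p,\xi)\|\geq\delta$ on $\partial\mathcal U$ for some $\delta>0$. The Leray–Schauder degree of $\mathrm{id}-\mathcal K(p,\cdot)$ on the slice $\mathcal U_p$ is independent of $p$. For $p=p_0$ the only solution is $\xi=0$, by (2.2), and the derivative of $\mathcal K(p_0,\cdot)$ vanishes there. The degree is therefore one.

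Approximate $\mathcal K$ on $\overline{\mathcal U}$, within $\delta/3$, by a continuous map $\mathcal K'$ with values in a finite-dimensional subspace $F\subset\mathcal X$. Next, approximate $\xi-\mathcal K'(p,\xi)$ on $\overline{\mathcal U}\cap(P\times F)$, within $\delta/3$, by a smooth $F$-valued map $\Phi$ having $0$ as a regular value. Then $Z=\Phi^{-1}(0)\cap\mathcal U$ is a closed oriented $m$-manifold.

Let $f\colon Z\to P$ be the projection. At a regular value $p$ of $f$, the signed count of $f^{-1}(p)$ is the Brouwer degree of $\Phi(p,\cdot)$, which is the Leray–Schauder degree computed above. Finally, set $u_\zeta=\Pi(h_p+\xi)$ for $\zeta=(p,\xi)$. ∎

## 4. Maps to the round sphere

In this section we prove Theorem 1.2. We introduce a class of symmetric maps which can degenerate only at the origin, and then use Proposition 3.1 to show that they do degenerate.

### 4.1 Admissible maps

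Let $\Gamma$ be generated by

- the rotations $(z,s)\mapsto(e^{i\theta}z,s)$, acting in the same way on the domain and the target;
- the involution acting by $(z,s)\mapsto(\bar z,-s)$ on the domain and by $(z,s)\mapsto(-\bar z,s)$ on the target.

An equivariant map is determined by its restriction $w(\rho,s)=u(\rho,0,s)$ to the disc $D=\{\rho^2+s^2\leq1\}$:
$$u(\rho e^{i\varphi},s)=\big(e^{i\varphi}(w_1+iw_2),\,w_3\big).$$
The function $w_1$ is odd in both variables, $w_2$ is odd in $\rho$ and even in $s$, and $w_3$ is even in both. Unlike in [HLP92, DW11], we do not require $w_2$ to vanish. The quotient
$$W=\frac{w_1}{\rho s}=\int_0^1\!\!\int_0^1\partial_\rho\partial_sw_1(t\rho,t's)\,dt\,dt'$$
is continuous on $D$ and depends continuously on $u\in C^2$.

**Definition 4.1.** A smooth equivariant map is *admissible* if $W>0$ on $D$.

The maps $g_b$ are equivariant, and they satisfy $w_1=\kappa\rho s$ with
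$$\kappa=\frac2{1+b^2}.$$
They extend to a smooth family over the circle $P=\mathbb R\cup\{\infty\}$, with $g_\infty\equiv e_3$.

**Lemma 4.2.** *Let $u$ be a smooth equivariant harmonic map with boundary values $g_b$, $b\in\mathbb R$. If $u$ is admissible, or if $\sup|\nabla u|<1$, then $W\geq\kappa$.*

*Proof.* On the quarter disc $\{\rho>0,\ s>0\}$ we have
$$\mathcal Lw_1=-|\nabla u|^2w_1,\qquad\mathcal L=\partial_\rho^2+\rho^{-1}\partial_\rho+\partial_s^2-\rho^{-2}.$$
If $|\nabla u|<1$, then $|\nabla u|^2-\rho^{-2}<0$, so $w_1$ has no negative interior minimum. Thus $w_1\geq0$ on the quarter disc in both cases.

Since $\mathcal L(\rho s)=0$, it follows that $\mathcal L(w_1-\kappa\rho s)\leq0$. The function $w_1-\kappa\rho s$ vanishes on the boundary of the quarter disc, so it is non-negative. ∎

### 4.2 A maximum principle

The next estimate prevents bubbling along the axis. The function $\lambda$ in its proof measures the size and phase of a bubble centered on the axis. The argument is in the spirit of the maximum principle of Jäger and Kaul [JK79] for maps into a hemisphere.

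**Proposition 4.3.** *An admissible harmonic map with boundary values $g_b$, $b\in\mathbb R$, satisfies*
$$|u(z,s)-e_3|\leq16(1+b^2)\frac{|z|}{|s|^3}.$$

*Proof.* By symmetry it suffices to consider $s>0$. On the axis $u=\pm e_3$, and the boundary values show that $u=e_3$ there. By admissibility,
$$\lambda=\frac{\rho\,(1+w_3)}{w_1-iw_2}$$
is smooth on $D\cap\{s>0\}$, is even in $\rho$, and has positive real part $\alpha=\operatorname{Re}\lambda$. On $\partial D$ we have $\lambda=s+ib$. For $\rho\neq0$, Lemma 4.2 gives
$$\alpha=\frac{\rho\,w_1}{1-w_3}\geq\frac{\rho^2s}{1+b^2}. \tag{4.1}$$

The stereographic coordinate $V=(u_1+iu_2)/(1-u_3)$ equals $\lambda/\bar z$. It satisfies
$$\Delta V=\frac{2\bar V}{1+|V|^2}\,\nabla V\cdot\nabla V,$$
where the dot product is complex bilinear. Since $1/\bar z$ is harmonic and $\nabla\bar z\cdot\nabla\bar z=0$,
$$\bar z\,\Delta V=\lambda_{\rho\rho}+\lambda_{ss}-\frac{\lambda_\rho}\rho,\qquad\bar z^2\,\nabla V\cdot\nabla V=\lambda_\rho^2+\lambda_s^2-\frac{2\lambda\lambda_\rho}\rho .$$
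Setting $\tau=|\lambda|^2/(\rho^2+|\lambda|^2)\in(0,1]$, we obtain
$$\lambda_{\rho\rho}+\lambda_{ss}+(4\tau-1)\frac{\lambda_\rho}\rho=2\tau\,\frac{\lambda_\rho^2+\lambda_s^2}\lambda .$$
For every $\xi\in\mathbb C$,
$$\frac{(\operatorname{Re}\xi)^2}{\operatorname{Re}\lambda}-\operatorname{Re}\frac{\xi^2}\lambda=\frac{\big(\operatorname{Im}(\xi\bar\lambda)\big)^2}{|\lambda|^2\operatorname{Re}\lambda}\geq0 .$$
Taking real parts in the equation for $\lambda$ therefore gives
$$\alpha_{\rho\rho}+\alpha_{ss}+(4\tau-1)\frac{\alpha_\rho}\rho\leq2\tau\,\frac{|\nabla\alpha|^2}\alpha. \tag{4.2}$$
By continuity, this also holds at $\rho=0$, where $\tau=1$ and $\alpha_\rho/\rho$ is read as $\alpha_{\rho\rho}$.

Fix $\sigma\in(0,1)$ and let $\psi=\rho^2+(s-\sigma)^2$. The quotient $\alpha/\psi$ tends to infinity at $(0,\sigma)$, so it attains a minimum $d>0$ on $D\cap\{s\geq\sigma\}$. Suppose that the minimum is attained at an interior point. There $\alpha=d\psi$ and $\nabla\alpha=d\nabla\psi$, and the Hessian of $\alpha-d\psi$ is non-negative. The left-hand side of (4.2) is then at least $(2+8\tau)d$. This includes the case $\rho=0$, where $4\tau-1>0$. The right-hand side equals $8\tau d$, a contradiction.

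So the minimum is attained on the boundary. On $\partial D$ we have $\alpha=s\geq\sigma$ and $\psi\leq1$. On $\{s=\sigma\}$ we use (4.1). In both cases $d\geq\sigma/(1+b^2)$. Taking $\sigma=s/2$ gives
$$\alpha(\rho,s)\geq\frac{s^3}{8(1+b^2)} .$$
The proposition follows, since $|u-e_3|=2|z|/\sqrt{|z|^2+|\lambda|^2}\leq2|z|/\alpha$. ∎

### 4.3 Compactness away from the origin

Off the axis, energy could only concentrate on circles. This is excluded by their curvature.

**Lemma 4.4.** *Let $u_i\colon\overline B\to S^2$ be smooth equivariant harmonic maps with limit $(u,\mu)$. Then the blow-up set is contained in the axis.*

*Proof.* Suppose that $a\in\mathcal S$ lies at distance $\rho_0>0$ from the axis, and let $\mathcal C$ be its orbit under the rotations. For small $r$ there are at least $\rho_0/r$ disjoint rotated copies of $\overline B_r(a)$. Hence $\mu(\mathcal C)\geq\varepsilon_0\rho_0$ by Corollary 2.4. In particular, such circles cannot accumulate away from the axis, so $\mathcal S$ coincides with $\mathcal C$ near $\mathcal C$.

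Near the point of $D$ corresponding to $\mathcal C$, the restriction $w$ of $u$ is a $W^{1,2}$ weak solution of
$$w_{\rho\rho}+w_{ss}+|\nabla w|^2w=-\frac{w_\rho}\rho+\frac{(w_1,w_2,0)-(w_1^2+w_2^2)\,w}{\rho^2}.$$
The right-hand side is in $L^2$. Apply (F3) on a small smooth simply connected subdomain of $D$ whose closure is a relative neighborhood of that point. The trace of $w$ on its boundary is continuous, so $u$ is continuous near $\mathcal C$. By (F2), it is smooth there, also when $\mathcal C\subset\partial B$.

Let $0\leq\eta\leq1$ be a cut-off function equal to one on the $\delta$-neighborhood of $\mathcal C$, supported in the $2\delta$-neighborhood, and with $|\nabla\eta|\leq2/\delta$. Let $e_\rho,e_\varphi$ be the unit cylindrical vector fields and take $X=\eta e_\rho$. Since $|\partial_\varphi u_i|\leq1$,
$$\langle S_{u_i},\nabla X\rangle=\frac\eta\rho S_{u_i}(e_\varphi,e_\varphi)+S_{u_i}(e_\rho,\nabla\eta)\geq\eta|\nabla u_i|^2-\frac{2\eta}{\rho^3}-|\nabla\eta||\nabla u_i|^2 .$$
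On $\partial B$ we have $X\cdot\nu=\eta\rho$, and on the support of $\nabla\eta$ the convergence is smooth. Passing to the limit in (2.1) gives
$$\mu(\mathcal C)\leq\int_B\Big(\frac{2\eta}{\rho^3}+|\nabla\eta||\nabla u|^2\Big)+\int_{\partial B}\frac\eta\rho|\nabla g|^2=O(\delta).$$
Thus $\mu(\mathcal C)=0$, a contradiction. ∎

**Proposition 4.5.** *Let $u_i$ be admissible harmonic maps with boundary values $g_{b_i}$ and limit $(u,\mu)$, where $b_i\to b\in\mathbb R$. Then $\mathcal S\subset\{0\}$.*

*Proof.* By Lemma 4.4 it suffices to consider a point $a\neq0$ on the axis. For small $r$, Proposition 4.3 gives $|u_i-e_3|\leq Cr$ on $\overline B\cap B_{2r}(a)$, uniformly in $i$. On this set the function $h_i=|u_i-e_3|^2$ satisfies
$$\Delta h_i=2(u_i\cdot e_3)|\nabla u_i|^2\geq|\nabla u_i|^2 .$$
Let $\eta$ be a standard cut-off function equal to one on $B_r(a)$ and supported in $B_{2r}(a)$. Green's formula gives
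$$\int_{B\cap B_r(a)}|\nabla u_i|^2\leq\int_Bh_i\Delta\eta+\int_{\partial B}\big(\eta\,\partial_\nu h_i-h_i\,\partial_\nu\eta\big)\leq Cr^3+Cr^2\|\partial_\nu u_i\|_{L^2(\partial B)} .$$
The last norm is bounded by (2.2). Hence $\Theta(a)=0$. ∎

### 4.4 Formation of the singularity

*Proof of Theorem 1.2.* Let $\mathcal M$ be the space of equivariant solutions over $P=\mathbb R\cup\{\infty\}$, and set
$$\mathcal M'=\{(b,u)\in\mathcal M\mid b\in\mathbb R,\ u\text{ admissible}\}\cup\{(\infty,e_3)\}.$$
This set is open in $\mathcal M$. Indeed, admissibility is an open condition, and Lemma 4.2 applies near $(\infty,e_3)$.

We claim that $\mathcal M'$ is not compact. Otherwise, let $f\colon Z\to P$ and $u_\zeta$ be given by Proposition 3.1. By equivariance, the maps
$$\gamma_\rho(\zeta)=u_\zeta(\rho,0,0),\qquad0\leq\rho\leq1,$$
send $Z$ to the great circle on which the first coordinate vanishes. The map $\gamma_0$ takes values in $\{\pm e_3\}$, so it has degree zero. The map $\gamma_1$ is the composition of $f$ with the diffeomorphism
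$$b\longmapsto\frac{(0,\,2b,\,b^2-1)}{1+b^2},$$
so it has degree $\pm1$. Since $\gamma_\rho$ is a homotopy, this is a contradiction.

Choose a sequence $(b_i,u_i)$ in $\mathcal M'$ with no subsequence converging in $\mathcal M'$. We may assume that $b_i\in\mathbb R$, that $b_i\to b\in P$, and that $(u_i)$ has a limit $(u,\mu)$.

If $\mathcal S$ were empty, the convergence would be smooth. The limit would then lie in $\mathcal M'$, by Lemma 4.2 if $b\in\mathbb R$ and by (2.2) if $b=\infty$. So $\mathcal S\neq\emptyset$. In particular $\mu\neq0$, and so $b\neq\infty$ by (2.2). Proposition 4.5 now gives $\mathcal S=\{0\}$.

Since $\mu(B_r(0))\leq Cr$, the measure $\mu$ has no atom at $0$. Therefore $\mu=|\nabla u|^2dx$ and the convergence is strong. This proves (1), and shows that $u$ is stationary. If $u$ were continuous at $0$, it would be smooth by (F2), and $\Theta(0)$ would vanish. This proves (2).

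For (3), take any sequence $r_j\to0$. By (F4), along a subsequence the maps $u(r_j\,\cdot)$ converge weakly to a homogeneous map $\phi$, and their energy measures converge to $|\nabla\phi|^2dx+\mu'$. The equation $\operatorname{div}(u\times\nabla u)=0$ passes to weak limits, so $\phi$ restricts to a weakly harmonic map $S^2\to S^2$.

The involution in $\Gamma$ preserves the orientation of the domain sphere and reverses that of the target. Hence $\phi$ has degree zero, and it is constant by (F5). By equivariance $\phi=\pm e_3$. The set of subsequential limits of $u(r\,\cdot)$ in $L^2(B)$ is connected, so the sign does not depend on the sequence.

The support of $\mu'$ is a rotation invariant cone of locally finite length, so it lies in the axis. By homogeneity and the involution, $\mu'$ is $\theta$ times the length measure on the axis, where $2\theta=\Theta(0)>0$. By (F4) and (F5), $\theta$ is an integer multiple of $8\pi$.

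Finally, differentiating (1.1) gives $|\nabla g_b|^2=4(1+s^2)/(1+b^2)$. Interior monotonicity and (2.2) yield
$$2\theta\leq\int_B|\nabla u|^2\leq\int_{\partial B}|\nabla g_b|^2=\frac{64\pi}{3(1+b^2)}<32\pi .$$
Hence $\theta=8\pi$. ∎

## 5. General targets

In this section we prove Theorem 1.5. The main step is to show that a sequence cannot bubble unless its limit has an interior singularity. This follows from (2.2) once the convergence is known to be smooth near $\partial B$.

### 5.1 Concentration at the boundary

For targets without harmonic two-spheres, the next statement follows from Lin's boundary estimate [Lin99, Theorem B]. For general targets we use the curvature of $\partial B$. The idea of weighting the energy by the height above the tangent plane, and of blowing up at scales adapted to this weighted energy, is taken from the proof of boundary regularity for minimizers of the relaxed energy in [TZZ26, Section 3].

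**Proposition 5.1.** *Let $u_i\colon\overline B\to N$ be smooth harmonic maps with limit $(u,\mu)$. Then $\mathcal S\cap\partial B=\emptyset$.*

*Proof.* Suppose that a boundary point has density $\Theta>0$. For this proof, choose coordinates in which that point is the origin and
$$B=\{|x|^2<2y\},\qquad y=x_3 .$$
Set $H=\{y>0\}$ and $B_t=B_t(0)$.

We may assume that $(\partial_ju_i\cdot\partial_ku_i)\,dx$ converges to a positive semi-definite matrix-valued measure $Q$ with trace $\mu$. Set $S=\mu\,\mathrm{Id}-2Q$. Define $\mu_r(A)=r^{-1}\mu(rA)$, and similarly $Q_r$ and $S_r$. Passing to the limit in (2.1) and rescaling gives
$$\int\langle\nabla X,dS_r\rangle\leq Cr^2\int_{\partial(B/r)}\frac{|X|^2}{X\cdot\nu}. \tag{5.1}$$
On $\partial(B/r)$ we have $\nu=rx-e_3$ and $y=x\cdot\nu=\frac12r|x|^2$.

*Step 1: tangent measures.* Let $(\mu_0,Q_0)$ be the limit of $(\mu_r,Q_r)$ along a sequence $r_j\to0$. Then $\mu_0(B_t)=\Theta t$. Taking $X=\eta x$ in (5.1), for a test function $\eta\geq0$, the right-hand side is $O(r)$. Hence
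$$\int(\eta+x\cdot\nabla\eta)\,d\mu_0-2\int dQ_0(x,\nabla\eta)\leq0 .$$
For radial $\eta$ the first integral vanishes. Taking $\eta$ non-increasing, we find that $Q_0(x,x)=0$, and hence $Q_0(x,\cdot)=0$.

The first integral is therefore non-positive for every $\eta\geq0$. Applying this also to $\bar\eta-\eta$, with $\bar\eta\geq\eta$ radial, shows that it vanishes. This means that $\mu_0$ is invariant under rescaling.

Next take $X=-\chi(|x|)e_3$, with $\chi$ a non-increasing cut-off function. This gives $\int(-\chi')\,y|x|^{-1}d\mu_0\leq0$. Thus $\mu_0$ is supported in $\partial H$, and
$$\int dS_{r_j}(e_3,\nabla\chi)\longrightarrow0. \tag{5.2}$$

Let $\Sigma$ consist of the origin and the points $x\in\partial H$ with $\mu_0(\overline B_t(x))\geq\varepsilon_0t$ for all $t>0$. This is a cone. Counting small disjoint balls centered on it, we see that it is a finite union of rays. Let $A\subset\overline H\setminus\Sigma$ be compact. By Lemma 2.3, for large $j$ the maps $u^j=u(r_j\,\cdot)$ are smooth on $A\cap\overline B/r_j$, and on this set
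$$|\nabla u^j|\leq C_A,\qquad\mu_{r_j}=|\nabla u^j|^2dx. \tag{5.3}$$

*Step 2: choice of scales.* Let $M(r)=\int_{\overline B_r}y\,d\mu$. This function is bounded and upper semi-continuous. Since $\frac12|x|^2\leq y\leq|x|$ on $\overline B$ and $\Theta>0$, we have
$$cr^3\leq M(r)\leq Cr^2$$
for small $r$. Let $R_j$ maximize $r^{-7/2}M(r)$ on $[1/j,\infty)$, and let $r_j$ maximize $r^{-3/2}M(r)$ on $(0,R_j]$. Then $R_j\to0$, and
$$M(tr_j)\leq\max(t^{3/2},t^{7/2})\,M(r_j)\quad\text{for all }t>0 .$$

Pass to a subsequence to which Step 1 applies, and set $\epsilon_j^2=r_j^{-2}M(r_j)$. Then $\epsilon_j^2\geq cr_j$, and $\epsilon_j\to0$ because $y\mu_0=0$. After passing to a further subsequence,
$$\epsilon_j^{-2}y\,\mu_{r_j}\rightharpoonup\Lambda,\qquad\epsilon_j^{-2}y\,Q_{r_j}\rightharpoonup\Xi,$$
where $\operatorname{tr}\Xi=\Lambda$ and
$$\Lambda(\overline B_1)\geq1,\qquad\Lambda(B_t)\leq\max(t^{3/2},t^{7/2}). \tag{5.4}$$

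Set $T=\Lambda\,\mathrm{Id}-2\Xi$. We claim that
$$\int\langle\nabla^2\eta,dT\rangle\leq0\quad\text{for every test function }\eta\geq0. \tag{5.5}$$
Choose a radial cut-off function $\chi$ as in Step 1, equal to one on the support of $\eta$, and take
$$X=y\nabla\eta-(\eta+C_1r_j\chi)e_3 .$$
On $\partial(B/r_j)$ we have $y|\nabla\eta|=O(r_j)$. So, for a large constant $C_1$ and all large $j$,
$$X\cdot\nu\geq\tfrac14(\eta+C_1r_j\chi),\qquad|X|\leq2(\eta+C_1r_j\chi)$$
there. The symmetric part of $\nabla(y\nabla\eta-\eta e_3)$ is $y\nabla^2\eta$. Thus (5.1) and (5.2) give
$$\int y\,\langle\nabla^2\eta,dS_{r_j}\rangle\leq o(r_j).$$
Dividing by $\epsilon_j^2\geq cr_j$ proves (5.5).

*Step 3: $\Lambda$ is supported in $\Sigma$.* Let $v_j=(u^j-g(0))/\epsilon_j$. On compact subsets of $\overline H\setminus\Sigma$:

- $|\Delta v_j|\leq C|\nabla v_j|$, by (5.3);
- $\int y|\nabla v_j|^2$ is bounded;
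- the boundary values have $C^2$ norm $\beta_j=O(r_j/\epsilon_j)\to0$.

Let $\overline B_t(x)$ be disjoint from $\Sigma$. Intersecting all balls with the domain, we claim that
$$\sup_{B_{t/2}(x)}|\nabla v_j|^2\leq C\Big(t^{-4}\int_{B_t(x)}y|\nabla v_j|^2+\beta_j^2\Big), \tag{5.6}$$
with $C$ independent of $j$. Let $x_0$ maximize $d^2|\nabla v_j|$, where $d=t-|\cdot-x|$. Write $d_0=d(x_0)$ and $\ell=|\nabla v_j(x_0)|$. If $\ell\leq\beta_j$, then (5.6) is clear. Otherwise, we use that $|\nabla v_j|\leq4\ell$ on $B_{d_0/2}(x_0)$. After rescaling, (F1) gives $|\nabla v_j|\geq\ell/2$ on $B_{cd_0}(x_0)$. Hence $d_0^4\ell^2\leq C\int_{B_t(x)}y|\nabla v_j|^2$, which proves (5.6).

A subsequence of $v_j$ therefore converges in $C^1_{\mathrm{loc}}(H)$ to a function $v$ which vanishes continuously on $\partial H\setminus\Sigma$. It is harmonic because $|\Delta v_j|\leq C\epsilon_j|\nabla v_j|^2$. By dominated convergence, $\Lambda=y|\nabla v|^2dx$ outside $\Sigma$. Moreover, $v\in L^2_{\mathrm{loc}}(\overline H)$, since for $0<y<1$
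$$|v(x',y)-v(x',1)|^2\leq\log(1/y)\int_0^1t\,|\partial_yv(x',t)|^2dt .$$

Extend $v$ by odd reflection, so that it is harmonic on $\mathbb R^3\setminus\Sigma$. Let $\eta$ be a test function which is odd in $y$, so that $|\eta|\leq C\operatorname{dist}(\cdot,\Sigma)$. Let $\chi_\delta$ be a standard cut-off function vanishing on the $\delta$-neighborhood of $\Sigma$ and equal to one outside the $2\delta$-neighborhood. The function $\Delta(\chi_\delta\eta)-\chi_\delta\Delta\eta$ is $O(1/\delta)$ and is supported on a set of volume $O(\delta^2)$. Its pairing with $v\in L^2_{\mathrm{loc}}$ therefore tends to zero, and $\int v\,\Delta\eta=0$. For even $\eta$ this holds trivially, so $v$ is harmonic on $\mathbb R^3$.

Estimate (5.6) now applies to $v$ on every $B_t\cap H$, with zero boundary values and, by scaling, with a constant independent of $t$. By (5.4), $|\nabla v|^2\leq Ct^{-1/2}$ on $B_{t/2}\cap H$ for all $t\geq1$. Hence $\nabla v=0$.

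*Step 4: the contradiction.* By (5.5), the distribution $\eta\mapsto\int\langle\nabla^2\eta,dT\rangle$ has a sign, so it is a measure. Consider a ray of $\Sigma$, which we may take to be the positive $x_1$-axis. Let $\eta$ be a test function whose support avoids the origin and the other rays. Let $\chi\geq0$ be a cut-off function on $[0,\infty)$, equal to one on $[0,1]$ and supported in $[0,2)$. The functions
$$\eta\cdot(x_2^2+x_3^2)\cdot\chi\big((x_2^2+x_3^2)/\delta^2\big)$$
tend to zero uniformly as $\delta\to0$, while their Hessians along $\Sigma$ equal $2\eta\operatorname{diag}(0,1,1)$. Hence $2\Xi_{11}=T_{22}+T_{33}=0$ on the ray.

It follows that the radial component of $T$ equals $\Lambda=\operatorname{tr}T$ on every ray. Also $\Lambda(\{0\})=0$ by (5.4). For radial $\eta\geq0$, inequality (5.5) therefore becomes
$$\int\eta''(|x|)\,d\Lambda\leq0 .$$
For $0<\delta<1$, define a compactly supported $\eta\geq0$ by $\eta'(t)=-\int_t^{t/\delta}\chi$. The function $\eta(|x|)$ is smooth, and $\eta''(t)=\chi(t)-\delta^{-1}\chi(t/\delta)$. Using (5.4), we obtain
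$$1\leq\int\chi(|x|)\,d\Lambda\leq\frac1\delta\int\chi(|x|/\delta)\,d\Lambda\leq C\delta^{1/2},$$
which is false for small $\delta$. ∎

**Corollary 5.2.** *Let $u_i\colon\overline B\to N$ be smooth harmonic maps with limit $(u,\mu)$. Then $u_i\to u$ smoothly near $\partial B$. If $u$ is continuous in $B$, then $u_i\to u$ smoothly on $\overline B$.*

*Proof.* The first statement follows from Proposition 5.1 and Corollary 2.4. If $u$ is continuous, then it is smooth by (F2), so it satisfies (2.2). The boundary integrals in (2.2) for $u_i$ converge to those for $u$, and hence so do the energies. Therefore $\mu=|\nabla u|^2dx$ and $\mathcal S=\emptyset$. ∎

### 5.2 The topological obstruction

*Proof of Theorem 1.5.* Take $\Gamma$ to be trivial. By Corollary 5.2, it suffices to show that $\mathcal M$ is not compact.

Let $\widetilde N$ be the universal cover of $N$, and let $Y$ be the space of null-homotopic continuous maps $\partial B\to\widetilde N$. Regard $\widetilde N\subset Y$ as the set of constant maps. Evaluation at a point is a fibration $Y\to\widetilde N$ with a section, and its fiber is a component of the double loop space of $\widetilde N$. Hence
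$$\pi_j(Y,\widetilde N)\cong\pi_{j+2}(N)\quad\text{for }j\geq1 .$$
These groups vanish for $j<m$, so the Hurewicz map $\pi_m(Y,\widetilde N)\to H_m(Y,\widetilde N)$ is an isomorphism. For $m=1$ this uses that $\pi_1(Y)\cong\pi_3(N)$ is abelian. Consequently, a lift $\tilde g\colon S^m\to Y$ of the essential family satisfies
$$\tilde g_*[S^m]\neq0\quad\text{in }H_m(Y,\widetilde N).$$

Suppose that $\mathcal M$ is compact, and apply Proposition 3.1 with $\mathcal M'=\mathcal M$. Each $u_\zeta$ has a unique lift $\tilde u_\zeta\colon\overline B\to\widetilde N$ with boundary values $\tilde g_{f(\zeta)}$, and this lift depends continuously on $\zeta$. The maps $x\mapsto\tilde u_\zeta(tx)$, for $x\in\partial B$ and $0\leq t\leq1$, deform $\tilde g\circ f$ into $\widetilde N$. Since $f$ has degree one,
$$\tilde g_*[S^m]=(\tilde g\circ f)_*[Z]=0,$$
a contradiction. ∎

We end with two questions which our method leaves open.

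**Problem 5.3.** Can the convergence in Theorem 1.5 always be made strong?

**Problem 5.4.** Does every closed aspherical manifold carrying a non-constant harmonic two-sphere admit a singular limit of smooth harmonic maps from $B$?

## Appendix A. Notation and standard results

The target is isometrically embedded in $\mathbb R^L$, so a smooth harmonic map satisfies $|\Delta u|\leq C|\nabla u|^2$. The energy carries no factor $\frac12$. We write $\nu$ for the outward unit normal and $e_3=(0,0,1)$. A weakly harmonic map is *stationary* if $\operatorname{div}S_u=0$ in the sense of distributions.

**(F1)** [GT01, Chapters 6 and 9]. Let $\Omega$ be a half-space or a ball of radius at least one, and let $x_0\in\overline\Omega$. Suppose that $|\nabla v|$ and $|\Delta v|$ are bounded by $K$ on $\Omega\cap B_1(x_0)$, as are the first and second tangential derivatives of $v$ along $\partial\Omega\cap B_1(x_0)$. Then $\nabla v$ has $C^{1/2}$ norm at most $CK$ on $\Omega\cap B_{1/2}(x_0)$. In particular, if $|\nabla v(x_0)|=1$, then $|\nabla v|\geq\frac12$ on $\Omega\cap B_c(x_0)$ for some $c=c(K)>0$. For harmonic maps with smoothly bounded boundary values, a gradient bound implies local bounds on all derivatives.

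**(F2)** [Sch84, LW08]. A continuous weakly harmonic map is smooth. For maps to $S^2$ we also use this up to the boundary, when the map is continuous up to the boundary and has smooth boundary values. It follows from linear theory, because $\operatorname{div}\big((u\cdot q)^2\,\nabla(u/(u\cdot q))\big)=0$ wherever $u\cdot q>0$, for a fixed vector $q$.

**(F3)** [MS09], extending [Riv07]. On the unit disc, let $w\in W^{1,2}$ solve $-\Delta w=\Omega\cdot\nabla w+e$ weakly, where $\Omega\in L^2$ is an antisymmetric matrix of vector fields and $e\in L^p$ with $p>1$. Then $w$ is continuous in the interior, and it is continuous up to the boundary if its trace is continuous. For maps to $S^2$, the term $|\nabla w|^2w$ has this form, with $\Omega_{jk}=w_j\nabla w_k-w_k\nabla w_j$. By conformal mapping, the result holds on smooth bounded simply connected planar domains.

**(F4)** [Lin99, Section 1], [LR02, Theorem A]. Let $u\colon B\to S^2$ be stationary. Then $r^{-1}\int_{B_r(0)}|\nabla u|^2$ is non-decreasing. Every sequence $r_j\to0$ has a subsequence along which $u(r_j\,\cdot)$ converges weakly to a map $\phi$, homogeneous of degree zero, and the energy measures converge to $|\nabla\phi|^2dx+\mu'$. The measure $\mu'$ is invariant under the rescaling $\mu'\mapsto r^{-1}\mu'(r\,\cdot)$, and it has the form $\theta\,\mathcal H^1$ on a closed set of locally finite length. At almost every point of this set, $\theta$ is a finite sum of energies of harmonic maps $S^2\to S^2$.

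**(F5)** [Hél02, LW08]. A weakly harmonic map $S^2\to S^2$ is smooth and holomorphic or antiholomorphic. Its energy is $8\pi$ times the absolute value of its degree.
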